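\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{problem}{Problem}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\T{\mathbb{T}}
\def\LE{\mathrm{LE}}
\def\eps{\varepsilon}
\def\sV{\mathsf{V}}
\def\sH{\mathsf{H}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The Lyapunov exponents of generic standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for a residual set of $C^2$ potentials $V$ on the circle, the
standard map $(q,p)\mapsto(q+p+V'(q),\,p+V'(q))$ has zero Lyapunov exponents
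almost everywhere. In particular, for every value of the parameter, all the
metric entropy of Chirikov's map can be removed by a $C^1$-small change of the
kick alone.

More generally, the Ma\~n\'e--Bochi dichotomy holds inside the family
$(x,y)\mapsto(y,\Phi(y)-x)$: for a generic $C^1$ circle map $\Phi$, this torus
diffeomorphism is Anosov or its exponents vanish almost everywhere. These two
cases are exactly the continuity points of the integrated exponent as a
function of $\Phi$.
\end{abstract}

\section{Introduction}

A rotor that receives periodic kicks from a potential $V$ is described by the
\emph{standard map}
$$
F_V(q,p)=\big(q+p+V'(q),\ p+V'(q)\big),
$$
an area preserving diffeomorphism of the torus. Chirikov's
experiments~\cite{Ch} with the kick $V'(q)=K\sin 2\pi q$ showed exponential
separation of most orbits for large $K$, and Sinai conjectured that the metric
entropy is positive for a positive measure set of parameters. One obstacle is
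the abundance of elliptic islands, found by Duarte~\cite{Du}. Positive
exponents were obtained after adding noise by Blumenthal, Xue,
Young~\cite{BXY}, and after a smooth conservative perturbation by Berger,
Turaev~\cite{BT}. A recent preprint~\cite{OAI} establishes positive entropy
for the sine map itself, for all large $K$; see also
Slijep\v{c}evi\'c~\cite{Sl}.

Here we show that the typical potential behaves in the opposite way:
\emph{for a residual set of $C^2$ potentials, the Lyapunov exponents of the
standard map are zero almost everywhere.}

In the space of \emph{all} area preserving $C^1$ diffeomorphisms of a surface,
a generic map is Anosov or has zero exponents. This was announced by Ma\~n\'e
and proved by Bochi~\cite{Bo}. There are versions in higher dimension, by
Bochi, Viana~\cite{BV}, Bochi~\cite{Bo2} and Avila, Crovisier,
Wilkinson~\cite{ACW}, and for Hamiltonian flows, by Bessa, Lopes
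Dias~\cite{BL}. These works use perturbations supported in small balls of the
phase space, and such perturbations leave the class of standard maps. To our
knowledge, it was open whether the dichotomy survives when only the potential
may be changed.

We use the mechanism of \cite{Bo,BV} for lowering an exponent: the expanding
Oseledets direction is sent to the contracting one in the middle of a long
orbit segment. Two difficulties arise. First, the required correction is a
function of two variables, and it has to be realized with a precision that is
exponential in the length of the segment. We only have a function of one
variable at our disposal. Second, a change of the potential acts on a whole
vertical strip, including the orbits that we do not want to disturb.

To deal with the first, we show that \emph{five alternating shears can produce
a linear shear whose size is an arbitrary continuous function of both
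variables, with arbitrary precision, on a fixed proportion of the points.}
The device is a geometric form of the two-server scheme for private information
retrieval of Chor, Goldreich, Kushilevitz, Sudan~\cite{CGKS}. Fine digits of the
position serve as registers of unknown content, as in Ben-Or, Cleve~\cite{BC}.
To deal with the second, we give up controlling most orbits at once. The
derivative is changed appreciably only on a set so sparse that a segment of the
relevant length meets it a bounded number of times on average. This lowers the
exponent by a definite amount, and the operation can be repeated.

\subsection{Generic potentials}

Let $\T=\R/\Z$ and let $\mu$ be Lebesgue measure on $\T^2$. If $f$ is a $C^1$
diffeomorphism preserving $\mu$, then
$\lambda(z)=\lim_n\frac1n\log\|Df^n_z\|\ge0$ exists almost everywhere, and the
\emph{Lyapunov exponents} at $z$ are $\pm\lambda(z)$.

\begin{theorem}\label{t.potential}
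For every $V$ in a residual subset of $C^2(\T,\R)$, the Lyapunov exponents of
$F_V$ vanish $\mu$-almost everywhere.
\end{theorem}

By Ruelle's inequality $h_\mu(f)\le\int\lambda\,d\mu$ (see \cite{Ru}), these
maps have zero metric entropy.

\begin{example}
For every $K$, the kick $K\sin2\pi q$ is a $C^1$ limit of kicks with zero mean
and zero metric entropy. Since $\int\lambda\,d\mu$ is upper semi-continuous, it
is also a $C^1$ limit of trigonometric polynomials whose metric entropies tend
to zero. So no positive lower bound for the entropy of Chirikov's map is stable
under $C^1$-small changes of the kick, even analytic ones.
\end{example}

The next statement contrasts with the result of \cite{OAI} for the sine family.

\begin{corollary}\label{c.family}
For every $V$ in a residual subset of $C^2(\T,\R)$, the parameters $K$ for which
$F_{KV}$ has zero exponents almost everywhere form a dense $G_\delta$ subset
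of~$\R$.
\end{corollary}

\subsection{Dichotomy for circle maps of any degree}

To $\Phi\in C^1(\T,\T)$ we associate the area preserving diffeomorphism
$$
f_\Phi:\T^2\to\T^2,\qquad f_\Phi(x,y)=(y,\Phi(y)-x).
$$
When $\Phi(x)=2x+V'(x)$, the change of variables $q=y$, $p=y-x$ turns $f_\Phi$
into $F_V$. We write $\lambda_\Phi$ for the upper exponent of $f_\Phi$, and
$\LE(\Phi)=\int\lambda_\Phi\,d\mu$.

\begin{theorem}\label{t.dichotomy}
For every $\Phi$ in a residual subset of $C^1(\T,\T)$, either $f_\Phi$ is Anosov
or $\LE(\Phi)=0$. Moreover, $\LE$ is continuous at a given
$\Phi\in C^1(\T,\T)$ if and only if one of these two conditions holds.
\end{theorem}

Both theorems come from one approximation result. For a real function $\psi$,
let $\|\psi\|_0=\sup|\psi|$ and $\|\psi\|_1=\max\{\|\psi\|_0,\|\psi'\|_0\}$. An
\emph{$\eps$-perturbation} of $\Phi$ is a map $\Phi+\psi$, where
$\psi\in C^1(\T,\R)$ satisfies $\|\psi\|_1\le\eps$ and $\int\psi=0$. The last
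condition says that $\psi$ derives from a potential. Smooth always means
$C^\infty$.

\begin{theorem}\label{t.main}
Suppose $\Phi\in C^1(\T,\T)$ and $f_\Phi$ is not Anosov. Then for all
$\eps,\delta>0$ there is a smooth $\eps$-perturbation $\Psi$ of $\Phi$ with
$\LE(\Psi)<\delta$.
\end{theorem}

\subsection{Related problems}

The proof uses the following feature of our family: if $\Phi$ is affine on an
interval, then $f_\Phi$ is affine on the corresponding strip. General twist maps
do not have it, and we do not treat them.

\begin{problem}
Does the billiard in a generic convex table of class $C^2$ have zero exponents
almost everywhere?
\end{problem}

\begin{problem}
Can the set of parameters in corollary~\ref{c.family} be shown to have full
Lebesgue measure, or zero Lebesgue measure, for generic $V$?
\end{problem}

\section{Preliminaries}

Lebesgue measure on $\T$, $\R$ or $\R^2$ is also denoted by $|\cdot|$. For
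$u=(u_1,u_2)\in\R^2$ we put $u^\perp=(-u_2,u_1)$, so that
$\det(u,u')=\langle u^\perp,u'\rangle$.

\subsection{Positions and slopes}

Write $f_\Phi^j(z)=(x_j,x_{j+1})$. The \emph{positions} $x_j=x_j^\Phi(z)$
satisfy
$$
x_{j+1}+x_{j-1}=\Phi(x_j),\qquad j\in\Z,
$$
and each map $x_j:\T^2\to\T$ sends $\mu$ to Lebesgue measure. Given real
numbers $v_1,v_2,\dots$, let
$$
A(v)=\begin{pmatrix}0&1\\-1&v\end{pmatrix},\qquad P_j=A(v_j)\cdots A(v_1).
$$
The rows of $P_j$ are $\ell_j$ and $\ell_{j+1}$, where $\ell_0=(1,0)$,
$\ell_1=(0,1)$ and $\ell_{j+1}=v_j\ell_j-\ell_{j-1}$. We call the $\ell_j$ the
\emph{rows} of the sequence $(v_j)$. As $\det(\ell_j,\ell_{j+1})=1$,
\begin{equation}\label{e.kick}
P_j\,\ell_j^\perp=(0,1).
\end{equation}
Thus adding $(0,t)$ at time $j$ has the same effect as adding $t\ell_j^\perp$ to
the initial vector. For the \emph{slopes} $v_j=\Phi'(x_j(z))$ along an orbit, we
have $P_j=(Df^j_\Phi)_z$ and $\ell_j=\nabla x_j(z)$.

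\subsection{Semi-continuity, Oseledets directions}

Let $f=f_\Phi$. By the subadditive ergodic theorem, every measurable invariant
set $Z$ satisfies
\begin{equation}\label{e.inf}
\int_Z\lambda_\Phi\,d\mu=\inf_{n\ge1}\frac1n\int_Z\log\|Df^n\|\,d\mu .
\end{equation}
In particular $\LE$ is upper semi-continuous on $C^1(\T,\T)$. We shall also meet
a weaker kind of convergence.

\begin{lemma}\label{l.weak}
Suppose $\Psi_k\to\Phi$ uniformly, and the derivatives $\Psi_k'$ are uniformly
bounded and converge to $\Phi'$ in measure. Then $f_{\Psi_k}^n\to f^n$ uniformly
for each $n\in\Z$, and $\log\|Df^n_{\Psi_k}\|\to\log\|Df^n\|$ in $L^1(\mu)$ for
each $n\ge1$.
\end{lemma}

\begin{proof}
The first claim is clear. Since $x_j^{\Psi_k}$ is uniformly distributed,
$(\Psi_k'-\Phi')\circ x_j^{\Psi_k}\to0$ in measure. Also
$\Phi'\circ x_j^{\Psi_k}\to\Phi'\circ x_j^\Phi$ uniformly. So the slopes converge
in measure, and the second claim follows by bounded convergence.
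\end{proof}

By Oseledets' theorem~\cite{Os}, at almost every $z$ with $\lambda(z)>0$ there
are transverse lines $E^u_z$, $E^s_z$ such that, as $j\to\pm\infty$,
$\frac1j\log\|Df^j_ze\|$ tends to $\lambda(z)$ for non-zero $e\in E^u_z$ and to
$-\lambda(z)$ for non-zero $e\in E^s_z$. Part~2 of the next lemma is the
cancellation used in \cite{Bo,BV}.

\begin{lemma}\label{l.oseledets}
The following holds for almost every $z$.
\begin{enumerate}
\item The non-negative numbers
$$
\omega_n(z)=\frac1n\max_{0\le i\le j\le n}
\Big[\log\|Df^{j-i}_{f^i(z)}\|-(j-i)\lambda(z)\Big]
$$
tend to zero.
\item If $\lambda(z)>0$ and $N\in\mathrm{SL}(2,\R)$ sends $E^u_z$ to $E^s_z$, then
$$
\limsup_{n\to\infty}\ \max_{n/4\le l\le n/2}\
\frac1n\log\big\|Df_z^{n-l}\,N\,(Df_z^{-l})^{-1}\big\|\le\frac{\lambda(z)}2 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\det(e,e')=1$ and $P,Q\in\mathrm{SL}(2,\R)$. Then
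$PQ^{-1}u=\det(u,Qe')Pe-\det(u,Qe)Pe'$ for every $u$, so
$$
\|PQ^{-1}\|\le\|Pe\|\,\|Qe'\|+\|Pe'\|\,\|Qe\|.
$$
Take $e\in E^u_z$ and $e'\in E^s_z$, or any such basis if $\lambda=\lambda(z)=0$.
For $P=Df^j_z$ and $Q=Df^i_z$, the right hand side is at most
$\exp((j-i)\lambda+o(n))$. For $P=Df_z^{n-l}N$ and $Q=Df_z^{-l}$, it is at most
$\exp(|n-2l|\lambda+o(n))$. The error terms are uniform in $i,j,l\in[0,n]$.
\end{proof}

\subsection{Hyperbolic sets and ergodic components}

We use four known results.

\begin{itemize}
\item[(F1)] A compact invariant set of $f_\Phi$ is uniformly hyperbolic if and
only if no non-zero tangent vector over it has a bounded full orbit under
$Df_\Phi$. See \cite[Theorem~1.2]{DFLY}.
\item[(F2)] A compact invariant hyperbolic set of a smooth area preserving
diffeomorphism of $\T^2$ has measure zero or equals $\T^2$. See \cite{BV2,Xia}.
\item[(F3)] For such a diffeomorphism the set $\{\lambda>0\}$ is, modulo a null
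set, an at most countable union of invariant sets of positive measure, on each of
which $\mu$ is ergodic. See Pesin~\cite{Pe}.
\item[(F4)] An Anosov diffeomorphism of a torus acts hyperbolically on the first
homology group~\cite{Ma}. Hence $f_\Phi$ is not Anosov if $\Phi$ has degree~$2$.
\end{itemize}

\subsection{Separation of positions}

A change of $\Phi$ cannot distinguish two times at which an orbit has the same
position. The next lemma removes such coincidences. Given an open set
$U\subset\T$, say that an orbit \emph{crosses $U$ on the way to time $j$} if
$x_k,x_{k+1}\in U$ for some $k$ with $0<k<k+1<j$ or $j<k<k+1<1$.

\begin{lemma}\label{l.separation}
Let $\Phi$ be smooth, let $U\subset\T$ be open and non-empty, and let
$\phi_1,\dots,\phi_L:\T^2\to\T$ be continuous. There are smooth functions $\chi$
with zero mean, vanishing outside $U$ and with $\|\chi\|_1$ arbitrarily small,
such that $\Psi=\Phi+\chi$ has the following property. For almost every $z$, if
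the $f_\Psi$-orbit of $z$ crosses $U$ on the way to time $j$, then
$$
x_j^\Psi(z)\notin\{\phi_1(z),\dots,\phi_L(z)\}.
$$
\end{lemma}

\begin{proof}
For each closed arc in $U$ with rational endpoints, take a smooth function with
zero mean, supported in the arc and nowhere zero on its middle third. List these
functions as $\chi_1,\chi_2,\dots$ and scale them so that
$\|\chi_i\|_{C^i}\le2^{-i}\eta$, with $\eta$ small. Consider
$\Psi_t=\Phi+\sum t_i\chi_i$, where $t\in(0,1)^\N$ carries the product measure.

Let $j>0$. Differentiating the recurrence for the positions gives
\begin{equation}\label{e.green}
\frac{\partial x_j}{\partial t_i}=\sum_{k=1}^{j-1}G_k\,\chi_i(x_k),
\qquad G_k=\det(\nabla x_k,\nabla x_j).
\end{equation}
Suppose that the orbit crosses $U$ on the way to time $j$. Two consecutive
gradients form a basis and $\nabla x_j\ne0$, so there is $0<k<j$ with $x_k\in U$
and $G_k\neq0$. The gradient of a smooth function vanishes almost everywhere on
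its zero set. So, for each $t$ and almost every $z$, any equality $x_{k'}=x_k$
implies $\nabla x_{k'}=\nabla x_k$, and hence $G_{k'}=G_k$. Choose $i$ such that
$\chi_i(x_k)\ne0$ and $\chi_i$ vanishes on
$\{x_1,\dots,x_{j-1}\}\setminus\{x_k\}$. Then \eqref{e.green} is a positive
integer multiple of $G_k\chi_i(x_k)$, so it is not zero.

For fixed $i,j,l$, the set of $(t,z)$ where $x_j=\phi_l(z)$ and
$\partial x_j/\partial t_i\ne0$ meets each line in the direction of $t_i$ in a
countable set. Therefore it is null. For $j<0$ the argument is the same, with
$-\sum_{k=j+1}^{0}$ in \eqref{e.green}. By Fubini's theorem, almost every $t$
has the required property.
\end{proof}

Take $U=\T$ and $\phi_1=x_0$. The sets $\{x_1=x_0\}$ and
$\{x_2=x_0\}=\{\Psi(x_1)=2x_0\}$ are always null. Using the invariance of $\mu$,
we conclude that every smooth $\Phi$ has arbitrarily small smooth perturbations
such that
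\begin{equation}\label{e.distinct}
\text{for almost every $z$, the positions $x_j(z)$, $j\in\Z$, are distinct.}
\end{equation}

\section{Geometric consequences of non-hyperbolicity}\label{s.switch}

In this section we create orbit segments along which changes of $\Phi$ act as
exact shears in prescribed directions. Fix unit vectors $\xi_1,\xi_2,\xi_3$ that
span three lines at mutual angles $\pi/3$.

\begin{definition}
A finite sequence $(v_1,\dots,v_L)$ is an \emph{$\eps$-switching word} if there
are fifteen times in $[1,L]$ at which its rows satisfy $\|\ell_j\|^2>8/\eps$ and
are parallel, in increasing order of time, to
$$
\xi_1,\xi_1^\perp,\xi_1,\xi_1^\perp,\xi_1,\qquad
\xi_2,\xi_2^\perp,\xi_2,\xi_2^\perp,\xi_2,\qquad
\xi_3,\xi_3^\perp,\xi_3,\xi_3^\perp,\xi_3 .
$$
These times form three \emph{groups} of five. A point $z$ is an
\emph{$\eps$-switch} for $\Phi$ if, for some $L$, the positions
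$x_{-1},\dots,x_{L+2}$ are distinct, $\Phi$ is affine near each of
$x_1,\dots,x_L$, and the slopes there form an $\eps$-switching word. We denote by
$\Sigma(\Phi,\eps)$ the open invariant set of points whose orbit contains an
$\eps$-switch.
\end{definition}

\begin{proposition}\label{p.switch}
If $f_{\Phi_0}$ is not Anosov and $\eps,\delta>0$, then $\Phi_0$ has a smooth
$10\eps$-perturbation $\Phi$ such that $\mu(\Sigma(\Phi,\eps))>1-\delta$.
\end{proposition}

\subsection{Resonant blocks}

Call $(v_1,\dots,v_m)$ an \emph{$\eps$-resonant block} if there is a real
sequence $(u_j)$, vanishing outside $[2,m-1]$, with
$$
\sum_{j=1}^m(u_{j+1}+u_{j-1}-v_ju_j)^2<\eps^2\sum_ju_j^2 .
$$
This is an open condition, and it forces $m\ge3$.

Suppose the equation $u_{j+1}+u_{j-1}=v_ju_j$ has a bounded non-zero solution on
$\Z$. Then $(v_j)$ contains $\eps$-resonant blocks for every $\eps>0$. Indeed,
truncate the solution to $[-n,n]$. Only four terms appear on the left. They tend
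to zero if the solution is square summable; otherwise they stay bounded while the
right hand side tends to infinity.

\begin{lemma}\label{l.steer}
Let $(v_1,\dots,v_m)$ be $\eps$-resonant and let $E,F$ be lines through the origin
of $\R^2$. There is $t$ with $|t|<\eps$ and $A(v_m+t)\cdots A(v_1+t)E=F$.
\end{lemma}

\begin{proof}
We need a non-zero solution of $u_{j+1}+u_{j-1}-v_ju_j=tu_j$, $1\le j\le m$, with
$(u_0,u_1)\in E$ and $(u_m,u_{m+1})\in F$. If these conditions have the form
$u_0=\alpha u_1$ and $u_{m+1}=\beta u_m$, this is the eigenvalue problem for a
symmetric $m\times m$ matrix. If the first condition is $u_1=0$, delete the first
row and column; the equation at $j=1$ then defines $u_0$. Proceed likewise if the
second condition is $u_m=0$. In every case, resonance provides a vector whose norm
is multiplied by less than $\eps$ under the symmetric matrix. So there is an
eigenvalue in $(-\eps,\eps)$.
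\end{proof}

\begin{lemma}\label{l.word}
Let $(v_j)_{j\ge1}$ be a bounded sequence containing infinitely many
$\eps$-resonant blocks of the same length $m$. Then there is an $\eps$-switching
word $(v_1',\dots,v_L')$ with $|v_j'-v_j|<\eps$ for $1\le j\le L$.
\end{lemma}

\begin{proof}
Suppose $v_1',\dots,v_k'$ have been chosen, and let $\xi$ be a unit vector. It is
enough to extend the sequence up to some time $j>k$ at which $\ell_j=r\xi$ with
$r^2>8/\eps$, since this can then be done fifteen times.

Take infinitely many disjoint resonant blocks of length $m$ after time $k$. Let
$k'$ be the last time of the first one, and write the others as $[i+1,i+m]$,
$i\in I$. We claim that there are $v_j'$, $j>k'$, with $|v'_j-v_j|\le\eps/2$, such
that the matrices
$$
Q_i'=A(v_i')\cdots A(v_{k'+1}'),\qquad i\in I,
$$
are unbounded. We may assume that the unperturbed products $Q_i$, $i\in I$, are
bounded. Let $\tilde\ell_j$ be the first row of $Q_j$. By \eqref{e.kick}, adding
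$t$ to $v_j$ amounts to applying the shear
$u\mapsto u+t\langle\tilde\ell_j,u\rangle\tilde\ell_j^\perp$ to the initial vector,
successive changes being composed in the order of time. For $i\in I$, the vectors
$\tilde\ell_{i+1}$, $\tilde\ell_{i+2}$ are uniformly bounded and have determinant
$1$. So there is $c>0$ such that, for every $u$, one of them satisfies
$|\langle\tilde\ell,u\rangle|\,\|\tilde\ell\|\ge c\|u\|$. For one of the two values
$t=\pm\eps/2$, the corresponding shear multiplies $\|u\|^2$ by at least
$1+c^2\eps^2/4$. Doing this in each block proves the claim.

Fix $i\in I$ with $\|Q_i'\|$ large, keep the $v_j'$ for $k'<j\le i$, and leave the
slopes between time $k$ and the first block unchanged. Apply lemma~\ref{l.steer}
to the first block, to send the image of $\xi^\perp$ into the direction most
contracted by $Q_i'$. Apply it again to $[i+1,i+m]$, to send the resulting vector
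into $\{0\}\times\R$. The products over these two blocks are bounded
independently of $i$. Thus, at time $j=i+m$, the image of $\xi^\perp$ is
$(0,\theta)$ with $|\theta|\le\mathrm{const}/\|Q_i'\|$. It follows that
$\ell_j=r\xi$ for some $r$, and $1=\det(\ell_j,\ell_{j+1})=r\theta$. So $|r|$ is as
large as we wish.
\end{proof}

\subsection{Proof of proposition~\ref{p.switch}}

\paragraph{Step 1:} Almost every orbit is close to a switching word.
\smallskip

By (F1), some orbit of $f_{\Phi_0}$ carries a bounded non-zero solution, and so its
slopes contain an $\eps$-resonant block. Take a smooth $\eps$-perturbation
$\Phi_1$ of $\Phi_0$ that still has such an orbit and satisfies
\eqref{e.distinct}. The points whose full $f_{\Phi_1}$-orbit contains no
$\eps$-resonant block form a compact invariant proper subset of $\T^2$. It is
hyperbolic by (F1), and null by (F2).

By Poincar\'e recurrence, lemma~\ref{l.word} applies to the slopes of almost
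every point. Thus the open sets
$$
O_{\mathbf v}=\{z:\ |\Phi_1'(x_j^{\Phi_1}(z))-v_j|<\eps\text{ for }1\le j\le L\},
$$
where $\mathbf v=(v_1,\dots,v_L)$ ranges over the $\eps$-switching words, cover
almost all of $\T^2$. Choose finitely many words for which the union $O$ of these
sets has measure greater than $1-\delta$. Let $\mathcal V$ be the finite set of
their entries.

\paragraph{Step 2:} A random perturbation.
\smallskip

Let $\tau>0$ be small. Consider a Poisson process of intensity $1/\tau$ on $\T$,
whose points carry independent marks, uniformly distributed in $\mathcal V$. A
point $y$ with mark $v$ is \emph{active} if no other point lies within distance
$4\tau$, and $|\Phi_1'-v|<\eps$ on $[y-2\tau,y+2\tau]$. Fix a smooth
$\zeta:\R\to[0,1]$, supported in $(-2,2)$, equal to $1$ on $[-1,1]$, with
$|\zeta'|\le2$. Define $\Phi$ by adding to $\Phi_1$, for each active point, the
function
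$$
\zeta\Big(\frac{x-y}\tau\Big)\,\big[b+v(x-y)-\Phi_1(x)\big].
$$
Here we use local lifts, and $b$ is chosen to make the integral zero. The bracket
then vanishes somewhere in $[y-2\tau,y+2\tau]$, so it is bounded there by
$4\tau\eps$. The supports are disjoint. Hence $\Phi$ is a smooth
$9\eps$-perturbation of $\Phi_1$, and $\|\Phi-\Phi_1\|_0\le4\tau\eps$.

The germ of $\Phi$ at $x$ depends only on the process within distance $7\tau$ of
$x$. Suppose $v\in\mathcal V$ and $|\Phi_1'-v|<\eps$ on $[x-3\tau,x+3\tau]$. Then
$\Phi$ is affine with slope $v$ near $x$ whenever $[x-5\tau,x+5\tau]$ contains
exactly one point of the process, and this point lies in $(x-\tau,x+\tau)$ and has
mark $v$. This event has probability $p_0=2e^{-10}/\#\mathcal V$, which does not
depend on $\tau$.

\paragraph{Step 3:} Most orbits meet a switch.
\smallskip

Let $\mathbf v$ be one of the chosen words, and $L$ its length. Almost every
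$z\in O_{\mathbf v}$ has distinct positions for $\Phi_1$, and returns to
$O_{\mathbf v}$ under $f_{\Phi_1}$ at times $0<n_1<n_2<\cdots$ with gaps larger than
$L$. Fix such a point and an integer $k$. Take small disjoint intervals $U_j$
around the positions $x_j^{\Phi_1}(z)$, $-1\le j\le n_k+L+2$, such that
$|\Phi_1'-v_j|<\eps$ on $U_{n_i+j}$ for $1\le i\le k$ and $1\le j\le L$.

If $\tau$ is small, then for every realization $U_j$ contains the
$7\tau$-neighborhood of $x_j^\Phi(z)$. For $j\ge1$, this position is determined by
the process on $U_1\cup\dots\cup U_{j-1}$, which is independent of the process on
$U_j$. Reveal the process on $U_1,U_2,\dots$ in turn. Given what was revealed up to
index $n_i$, the probability that $f_\Phi^{n_i}(z)$ is an $\eps$-switch is at least
$p_0^L$. Therefore
$$
\mathbb P\big(z\notin\Sigma(\Phi,\eps)\big)\le(1-p_0^L)^k
$$
for all small $\tau$. Since $k$ is arbitrary, this probability tends to zero with
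$\tau$. By Fatou's lemma, the expectation of $\mu(\Sigma(\Phi,\eps))$ has lower
limit at least $\mu(O)>1-\delta$. So some realization has the required
property. \qed

\section{Compositions of five shears}\label{s.shears}

Let $J\subset\R$ be an open interval with $|J|<1$. In coordinates $(X,Y)$, write
$$
\sV_k(X,Y)=(X,Y+k(X)),\qquad \sH_k(X,Y)=(X+k(Y),Y),\qquad
N_t=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
$$
To a \emph{triple} $(w,s,h)$ of functions in $C_c^\infty(J)$ we associate
$$
T_{w,s,h}=\sV_{-w}\circ\sH_{-h}\circ\sV_s\circ\sH_h\circ\sV_w .
$$
A point $(X,Y)\in J\times J$ is \emph{clean} for the triple if
\begin{equation}\label{e.clean}
X\notin\supp w,\qquad Y\notin\supp h',\qquad X+h(Y)\in J\setminus\supp s .
\end{equation}
The clean points form an open set, on which $T_{w,s,h}$ is the identity.

The next proposition prescribes the derivative at clean points. It is essential
that the proportion $1/20$ depends neither on the function $t$ nor on the
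precision $\gamma$.

\begin{proposition}\label{p.shears}
Let $B$ be a compact set of positive measure whose points are clean for
$(w_0,s_0,h_0)$. Let $S,S'\subset J$ be open sets such that $X\in S$ and
$X+h_0(Y)\in S'$ for all $(X,Y)\in B$. Let $t:B\to[-4,4]$ be continuous and
$\gamma>0$. Then there are $w\in C_c^\infty(S)$, $s\in C_c^\infty(S')$,
$h\in C_c^\infty(J)$ and a measurable set $B'\subset B$ such that:
\begin{itemize}
\item[(i)] $\|w'\|_0\le8$, and $\|w\|_0$, $\|s\|_1$, $\|h\|_1$, $|\supp h'|$ are
less than $\gamma$;
\item[(ii)] $|B'|>|B|/20$;
\item[(iii)] the map $T=T_{w_0+w,\,s_0+s,\,h_0+h}$ satisfies
$\|DT_u-N_{t(u)}\|<\gamma$ for all $u\in B'$.
\end{itemize}
\end{proposition}

The idea is to regard $t$ as a table. The function $h$ stores each column at its own
frequency. The middle shear reads the column number and shifts $Y$ so as to reverse
the phase of that frequency only. The two horizontal shears then cancel, except for
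one entry of the table. The outer shears convert this tiny displacement into a
derivative.

\begin{proof}
We may assume $\gamma<1/20$. It suffices to obtain (iii) with $O(\gamma)$ in place of
$\gamma$, with an absolute implied constant.

\paragraph{Step 1:} The table.
\smallskip

The change of variables $(X,Y)\mapsto(X',Y)$, where $X'=X+h_0(Y)$, preserves area.
Take a fine grid in the new variables and shrink its intervals slightly. We obtain
disjoint closed intervals $K_1,\dots,K_d\subset S'$, finitely many disjoint closed
intervals $K'_\beta\subset J$, numbers $t_{\alpha\beta}\in[-4,4]$, and a compact set
$B_1\subset B$ with $|B_1|>0.9\,|B|$, with the following property. For each
$(X,Y)\in B_1$, the point $(X',Y)$ is interior to some $K_\alpha\times K'_\beta$, and
$|t(X,Y)-t_{\alpha\beta}|<\gamma$.

Choose smooth functions with values in $[0,1]$ as follows:
\begin{itemize}
\item $\zeta\in C_c^\infty(S)$, equal to $1$ near the projection of $B$ to the
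$X$-axis;
\item $\zeta_\alpha\in C_c^\infty(S')$, with disjoint supports, equal to $1$ on
$K_\alpha$;
\item $\tilde\zeta_\beta\in C_c^\infty(J)$, with disjoint supports, equal to $1$ on
$K'_\beta$, and such that $\sum_\beta|\supp\tilde\zeta_\beta'|<\gamma/2$.
\end{itemize}
Put $c_\alpha=\frac1{16}\sum_\beta t_{\alpha\beta}\tilde\zeta_\beta$, so that
$|c_\alpha|\le1/4$.

\paragraph{Step 2:} Definition of $w$, $s$, $h$.
\smallskip

Fix a smooth $1$-periodic function $W$ with $|W|\le4$, $|W'|\le7$ and
$$
W'(\theta)=16\big(\tfrac12-\theta\big)\quad\text{for }\theta\in[0.1,\,0.9].
$$
Fix a smooth $1$-periodic function $\Pi$ with values in $[0,1]$, equal to $0$ on
$[0.05,\,0.45]$ and to $1$ on $[0.55,\,0.95]$, and such that
$|\supp\Pi'\cap[0,1]|<\gamma/(2d)$.

Take rationally independent $\nu_1,\dots,\nu_d\in(0,1/400)$ with
$\|\Pi'\|_0\sum\nu_\alpha<\gamma$. Take $0<\gamma_1<1/100$ with
$d\,\|\Pi'\|_0\,\gamma_1<\gamma$. By Kronecker's theorem there are real numbers
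$r_1,\dots,r_d$ such that, modulo $1$,
\begin{equation}\label{e.kronecker}
|\nu_\alpha r_\alpha-\tfrac12|<\gamma_1,\qquad
|\nu_{\alpha'}r_\alpha|<\gamma_1\quad\text{for }\alpha'\ne\alpha .
\end{equation}
All these data are now fixed. For small $\sigma>0$, define
\begin{gather*}
w(X)=\sigma\,\zeta(X)\,W(X/\sigma),\qquad
s(X)=\sigma\sum_\alpha r_\alpha\zeta_\alpha(X),\\
h(Y)=\sigma\sum_\alpha c_\alpha(Y)\,\Pi(\nu_\alpha Y/\sigma).
\end{gather*}
As $\sigma\to0$, the norms $\|w\|_0$, $\|s\|_1$, $\|h\|_0$ tend to zero, while
$\|w'\|_0\le7+o(1)$ and $\|h'\|_0\le\gamma/4+o(1)$. The support of $h'$ is contained
in the union of the sets $\supp\tilde\zeta'_\beta$ and the $d$ sets
$\{Y\in J:\nu_\alpha Y/\sigma\in\supp\Pi'\}$. Each of the latter has measure less
than $\gamma/(2d)$ for small $\sigma$. This gives (i).

\paragraph{Step 3:} The derivative.
\smallskip

Let $B'$ consist of the points $(X,Y)\in B_1$ such that, with $\alpha,\beta$ as in
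step~1,
$$
X/\sigma\in[0.4,\,0.6]\quad\text{and}\quad\nu_\alpha Y/\sigma\in[0.6,\,0.9]
\pmod 1 .
$$
Rescaled periodic functions converge weakly to their means. So $|B'|\to0.06\,|B_1|$ as
$\sigma\to0$, and (ii) holds for small $\sigma$.

Follow a point of $B'$ through the five shears. By compactness and \eqref{e.clean},
if $\sigma$ is small then $w_0$ and $s_0$ vanish, and $h_0$ equals the constant
$h_0(Y)$, near the points where they are evaluated. The first four shears produce,
in turn,
\begin{align*}
Y_1&=Y+\sigma W(X/\sigma), & X_1&=X'+h(Y_1),\\
Y_2&=Y_1+\sigma r_\alpha, & X_2&=X+h(Y_1)-h(Y_2).
\end{align*}
Here $X_1$ is interior to $K_\alpha$, and $Y_1$, $Y_2$ are interior to $K'_\beta$.
Hence $X_2=X+\sigma\Delta$, where
$$
\Delta=\sum_{\alpha'}\frac{t_{\alpha'\beta}}{16}
\Big[\Pi(\nu_{\alpha'}Y_1/\sigma)-\Pi(\nu_{\alpha'}Y_1/\sigma+\nu_{\alpha'}r_\alpha)\Big].
$$
For $\alpha'=\alpha$, the two arguments lie in $[0.59,\,0.91]$ and $[0.08,\,0.42]$
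modulo $1$, so the bracket equals $1$. By \eqref{e.kronecker}, the other brackets are
at most $\|\Pi'\|_0\gamma_1$ in absolute value. Therefore
$|\Delta-t_{\alpha\beta}/16|<\gamma$, and in particular $|\Delta|<0.3$.

Let $\theta\in[0.4,\,0.6]$ be the fractional part of $X/\sigma$. The derivatives of the
three middle shears are within $\gamma$ of the identity. Both $\theta$ and
$\theta+\Delta$ belong to $[0.1,\,0.9]$. Thus
$$
DT=N_{-W'(\theta+\Delta)}\,\big(I+O(\gamma)\big)\,N_{W'(\theta)}
=N_{16\Delta}+O(\gamma)=N_{t(X,Y)}+O(\gamma),
$$
which is (iii).
\end{proof}

\section{Proof of theorems~\ref{t.potential}, \ref{t.dichotomy} and~\ref{t.main}}

We now show that the exponent carried by the orbits that meet a switch can be
removed.

\begin{proposition}\label{p.lower}
Let $\Phi$ be smooth and $\eps,\delta>0$. Suppose that the integral of $\lambda_\Phi$
over $\T^2\setminus\Sigma(\Phi,\eps)$ is less than $\delta$. Then $\Phi$ has a smooth
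$\eps$-perturbation $\Psi$ with $\LE(\Psi)\le4\delta$.
\end{proposition}

The proof occupies the next two subsections. Write $f=f_\Phi$, and fix $C\ge1$ such
that $\log\|Df_\Psi\|\le C$ for all $\eps$-perturbations $\Psi$ of $\Phi$.

\subsection{Admissible perturbations}

By (F3), there are ergodic components
$\Lambda_1,\dots,\Lambda_Q\subset\Sigma(\Phi,\eps)$ of positive measure such that the
complement $Z$ of their union satisfies $\int_Z\lambda_\Phi\,d\mu<\delta$. If $Q=0$
we take $\Psi=\Phi$, so assume $Q\ge1$.

Each $\Lambda_k$ contains a positive measure set of $\eps$-switches. Choose one of them,
$z_k$, which is a density point of $\Lambda_k$, and let $L_k$ be the length of its word.
The level sets of the functions $x_j$ are null. So, choosing the $z_k$ one after the
other, we may assume that all the positions
$$
x_{k,j}=x_j^\Phi(z_k),\qquad 1\le k\le Q,\quad -1\le j\le L_k+2,
$$
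are distinct. Call $-1$, $0$, $L_k+1$, $L_k+2$ the \emph{outer times} of $z_k$. Let $U$ be
an open neighborhood of the positions at outer times, whose closure contains none of the
other $x_{k,j}$.

Let $\ell_{k,j}$ be the rows of the word of $z_k$. For $0<\rho<1/4$, let $D_k$ be the open
disk of radius $\rho$ around $z_k$, and let $I_{k,j}$, $1\le j\le L_k$, be the closed
interval of radius $2\rho\|\ell_{k,j}\|$ around $x_{k,j}$. Fix $\rho$ so small that:
\begin{itemize}
\item the $I_{k,j}$ are disjoint from each other and from $\overline U$, and $\Phi$ is
affine on each of them;
\item $x_j^\Phi(\overline D_k)\subset U$ for the outer times $j$ of $z_k$.
\end{itemize}
Put $J=(-\rho,\rho)$ and $D=\bigcup_kD_k$.

Suppose $\ell_{k,j}=r\xi$, with $\xi$ a unit vector. To \emph{insert} a function
$\varphi\in C_c^\infty(J)$ at time $j$ means to add to $\Phi$, on $I_{k,j}$, the function
\begin{equation}\label{e.insert}
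x\longmapsto r^{-1}\varphi\big((x-x_{k,j})/r\big).
\end{equation}
Its derivative is bounded by $r^{-2}\|\varphi'\|_0$. By \eqref{e.kick}, its effect on the
orbit of $z_k+u$ is that of the shear
$u\mapsto u+\varphi(\langle\xi,u\rangle)\,\xi^\perp$ of the initial vector, as long as the
orbit follows the intervals $I_{k,j}$.

For each of the $3Q$ pairs $(k,i)$, $i\in\{1,2,3\}$, we use the coordinates
$X=\langle\xi_i,u\rangle$, $Y=\langle\xi_i^\perp,u\rangle$ for the point $z_k+u\in D_k$.
To insert a triple $(w,s,h)$ at $(k,i)$ means to insert $w,-h,s,h,-w$ at the five times of
the $i$-th group, with $\xi=\xi_i,\xi_i^\perp,\xi_i,\xi_i^\perp,\xi_i$ respectively. In the
coordinates $(X,Y)$, the five shears compose to $T_{w,s,h}$. We denote this map by
$T_{k,i}$.

\begin{definition}\label{d.admissible}
Given $\eta>0$, a map $\Psi$ is \emph{admissible} if $\int(\Psi-\Phi)=0$ and $\Psi$ is
obtained from $\Phi$ by
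\begin{itemize}
\item adding a smooth function $\chi$ that vanishes outside $U$, with $\|\chi\|_1<\eta$;
\item inserting at each pair $(k,i)$ a triple such that $\|w'\|_0\le8$ and the six numbers
$\|w\|_0$, $\|s\|_1$, $\|h\|_1$, $|\supp w|$, $|\supp s|$, $|\supp h'|$ are less than $\eta$.
\end{itemize}
A point of $D_k$ is \emph{clean for $\Psi$} if it is clean for the three triples at
$(k,1)$, $(k,2)$, $(k,3)$, each in its own coordinates.
\end{definition}

The map $\Phi$ itself is admissible. We now choose $\eta$. Since $r^2>8/\eps$ in
\eqref{e.insert}, admissible maps are $\eps$-perturbations of $\Phi$ when $\eta$ is small.
If $15\eta<\rho$, the fifteen shears keep a vector of norm less than $\rho$ inside the disk
of radius $2\rho$. By induction on $j$, every $z=z_k+u\in D_k$ then satisfies
$x_j^\Psi(z)\in I_{k,j}$ for $1\le j\le L_k$, and
\begin{equation}\label{e.passage}
f_\Psi^{L_k}(z_k+u)=f^{L_k}(z_k)+Df^{L_k}_{z_k}\big(T_{k,3}\circ T_{k,2}\circ T_{k,1}(u)\big).
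\end{equation}

By \eqref{e.inf}, and by ergodicity of the $\Lambda_k$, there are integers $m,M\ge1$ such
that the inequalities
\begin{equation}\label{e.finite}
\frac1m\int_Z\log\|Df_\Psi^m\|\,d\mu<\delta,\qquad
\mu\Big(\T^2\setminus\Big(Z\cup\bigcup_{j=0}^{M-1}f_\Psi^{-j}(D)\Big)\Big)<\frac\delta C
\end{equation}
hold for $\Psi=\Phi$. Any sequence of admissible maps with $\eta\to0$ converges to $\Phi$ as
in lemma~\ref{l.weak}, and $D$ is open. So, if $\eta$ is small, every admissible $\Psi$
satisfies \eqref{e.finite}, and also
\begin{equation}\label{e.outer}
x_j^\Psi(D_k)\subset U\quad\text{for the outer times $j$ of $z_k$.}
\end{equation}
By Fubini's theorem, the points of $J\times J$ that fail \eqref{e.clean} for one given triple
have measure at most $4\eta$. Thus the points of $D$ that are not clean have measure at most
$12Q\eta$. We fix $\eta$, once and for all, so that all the above holds and
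$$
12Q\eta<\frac{\delta}{2CM}.\qquad\text{We also set}\qquad\kappa=\frac\delta{6QCM}.
$$

\begin{lemma}\label{l.mass}
Let $\Psi$ be admissible, with $\LE(\Psi)>4\delta$. There are a pair $(k,i)$ and a set of
measure greater than $\kappa$ of clean points $z\in D_k$ such that $\lambda_\Psi(z)>\delta$
and the Oseledets directions of $f_\Psi$ at $z$ have slopes in $[-2,2]$ in the coordinates of
$(k,i)$.
\end{lemma}

\begin{proof}
The set $\Gamma=\{\lambda_\Psi>\delta\}$ is invariant under $f_\Psi$. By \eqref{e.inf} and
\eqref{e.finite},
$$
\LE(\Psi)\le\delta+\frac1m\int_\Gamma\log\|Df^m_\Psi\|\,d\mu
\le2\delta+C\mu(\Gamma\setminus Z)\le3\delta+CM\mu(\Gamma\cap D).
$$
So $\mu(\Gamma\cap D)>\delta/(CM)$, and the clean points of $\Gamma\cap D$ have measure greater
than $3Q\kappa$. A line makes an angle less than $\pi/6$ with at most one of the three lines
$\R\xi_i^\perp$. Hence, at almost every point of $\Gamma$, there is $i$ such that both $E^u$
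and $E^s$ make angles at least $\pi/6$ with $\R\xi_i^\perp$. Their slopes are then at most
$\sqrt3$ in absolute value. One of the $3Q$ pairs $(k,i)$ must account for measure greater
than $\kappa$.
\end{proof}

\subsection{Lowering the exponent by a definite amount}

Let $c=\delta\kappa/6000$.

\begin{lemma}\label{l.gain}
For every admissible $\Psi$ there is an admissible $\widetilde\Psi$ such that
$$
\LE(\widetilde\Psi)\le\max\{4\delta,\ \LE(\Psi)-c\}.
$$
\end{lemma}

Proposition~\ref{p.lower} follows by applying this lemma finitely many times, starting from
$\Phi$.

\begin{proof}
There are four steps.

\paragraph{Step 1:} Preparation.
\smallskip

Apply lemma~\ref{l.separation} to $\Psi$, the set $U$, and the functions $\phi_l=x_l^\Phi$,
$1\le l\le\max_kL_k$. If the correction is small, the new map is admissible and, by
semi-continuity, $\LE$ increases by less than $c$. We rename it $\Psi$. For every $k$ and
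almost every $z\in D_k$,
\begin{equation}\label{e.separated}
x_j^\Psi(z)\notin\{x_1^\Phi(z),\dots,x_{L_k}^\Phi(z)\}\quad\text{for all }j\notin[1,L_k].
\end{equation}
Indeed, for outer times this follows from \eqref{e.outer}, because $x_l^\Phi(z)\in I_{k,l}$.
For the remaining $j$, \eqref{e.outer} shows that the orbit crosses $U$ on the way to time $j$.

If $\LE(\Psi)\le4\delta$ we are done. Otherwise, it suffices to lower $\LE(\Psi)$ by $2c$. Write
$g=f_\Psi$ and $\lambda=\lambda_\Psi$. Take $(k,i)$ from lemma~\ref{l.mass}, put $L=L_k$, and let
$(w_0,s_0,h_0)$ be the triple inserted at $(k,i)$. On the set given by that lemma, let $t(z)$ be
the slope of $E^s_z$ minus the slope of $E^u_z$. Then $|t(z)|\le4$. Let $N(z)$ be the linear map
with matrix $N_{t(z)}$ in the coordinates $(X,Y)$; it sends $E^u_z$ to $E^s_z$.

By Lusin's theorem and part~2 of lemma~\ref{l.oseledets}, there are a compact set
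$B_0\subset D_k$ of clean points and an integer $n_0$ such that $\mu(B_0)>\kappa$, the function $t$
is continuous on $B_0$, and
\begin{equation}\label{e.cancel}
\frac1n\log\big\|Dg_z^{n-l}\,N(z)\,(Dg_z^{-l})^{-1}\big\|\le\lambda(z)-\frac\delta4
\end{equation}
for all $z\in B_0$, $n\ge n_0$ and $n/4\le l\le n/2$. On $B_0$ the function $h_0(Y)$ is locally
constant, so its values form a finite set $H$.

From now on $n$ is a large multiple of $4$, with $n\ge\max\{n_0,2L\}$.

\paragraph{Step 2:} A sparse set.
\smallskip

Let $a$ and $b$ be the first and last times of the $i$-th group, and write
$\ell_{k,a}=r_a\xi_i$ and $\ell_{k,b}=r_b\xi_i$. Divide $\overline J$ into $2^e$ equal closed
cells, and select each cell independently with probability $1/(4n)$. Let $\widehat S$ be the union
of the selected cells, and define
\begin{align*}
S&=\operatorname{int}\widehat S\setminus\supp w_0,\\
S^*&=(x_{k,a}+r_a\widehat S)\cup(x_{k,b}+r_b\widehat S)\subset I_{k,a}\cup I_{k,b},\\
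B&=\{z\in B_0:\ X(z)\in S,\text{ and }x_j^\Psi(z)\notin S^*\text{ for }|j|\le n,\ j\ne a,b\}.
\end{align*}

We estimate the probability that a given $z\in B_0$ belongs to $B$. Discarding a null set, assume
that neither $X(z)$ nor any position of $z$ corresponds to an endpoint of a cell, for any $e$. For
$j\in[1,L]\setminus\{a,b\}$, we have $x_j^\Psi(z)\in I_{k,j}$, which is disjoint from $S^*$. For
$j\notin[1,L]$, the event $x_j^\Psi(z)\in S^*$ is either impossible or amounts to the selection of
one cell. Now
$$
x_a^\Phi(z)=x_{k,a}+r_aX(z),\qquad x_b^\Phi(z)=x_{k,b}+r_bX(z).
$$
So \eqref{e.separated} shows that, for large $e$, this cell is not the one containing $X(z)$.
Hence, for large $e$,
$$
\mathbb P(z\in B)\ge\frac1{4n}\Big(1-\frac{2n}{4n}\Big)=\frac1{8n}.
$$
By Fatou's lemma, the expectation of $\mu(B)$ has lower limit greater than $\kappa/(8n)$ as
$e\to\infty$. Meanwhile $|\widehat S|\to|J|/(4n)$ in probability. We can therefore fix $e$ and a
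selection with
\begin{equation}\label{e.sparse}
|\widehat S|<\frac1n,\qquad\mu(B)>\frac\kappa{8n}.
\end{equation}
Replace $B$ by a compact subset that still satisfies \eqref{e.sparse}. We note that
\begin{equation}\label{e.tower}
B\cap g^{-l}(B)=\varnothing\quad\text{for }0<l\le n/2 .
\end{equation}
Indeed, suppose $z$ and $g^l(z)$ are in $B$. Since $g^l(z)$ is clean,
$x^\Psi_{a+l}(z)=x_a^\Psi(g^l(z))\in S^*\cap I_{k,a}$. As $a<a+l\le n$, this forces $a+l=b$. But
$x_b^\Psi(z)\in I_{k,b}$, a contradiction.

\paragraph{Step 3:} The perturbation.
\smallskip

Let $S'=J\cap(S+H)$, so that $|S'|\le\#H/n$. Apply proposition~\ref{p.shears} to $B$, $S$, $S'$ and
$t$, for a sequence of values $\gamma\to0$. We get triples $(w,s,h)$ and sets $B_\gamma\subset B$
with $\mu(B_\gamma)>\kappa/(160n)$. Define $\Psi_\gamma$ by replacing the triple at $(k,i)$ with
$(w_0+w,s_0+s,h_0+h)$, and then restoring the mean by adding a multiple of a fixed bump function
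supported in $U$. This multiple tends to zero with $\gamma$.

The supports of $w_0$ and $w$ are disjoint, so $\|(w_0+w)'\|_0\le8$. All the other inequalities in
definition~\ref{d.admissible} are strict, and $H$ does not depend on $n$. Hence $\Psi_\gamma$ is
admissible if $n$ is large and then $\gamma$ is small. Moreover, as $\gamma\to0$,
\begin{equation}\label{e.converge}
\Psi_\gamma\to\Psi\ \text{ uniformly on }\T,\qquad
\Psi_\gamma'\to\Psi'\ \text{ uniformly on the open set }\T\setminus S^* .
\end{equation}
Write $g_\gamma=f_{\Psi_\gamma}$ and
$$
G_\gamma=\bigcup_{n/4<l\le n/2}g_\gamma^{-l}(B_\gamma).
$$
Since $B$ is compact, \eqref{e.tower} also holds for $g_\gamma$ when $\gamma$ is small. The union is
then disjoint, and
\begin{equation}\label{e.G}
\mu(G_\gamma)>\frac n4\cdot\frac\kappa{160n}=\frac\kappa{640}.
\end{equation}

\paragraph{Step 4:} Estimate of the exponent.
\smallskip

Let $\omega_n$ be given by lemma~\ref{l.oseledets} for the map $g$, and put
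$$
\nu_n(z)=\#\{1\le j\le n:\ x_j^\Psi(z)\in S^*\},\qquad
R_n=\min\big\{C,\ (\nu_n+1)(\omega_n+C/n)\big\}.
$$
We claim that, for fixed $n$ and almost every $z$,
\begin{equation}\label{e.pointwise}
\limsup_{\gamma\to0}\Big[\frac1n\log\|(Dg_\gamma^n)_z\|+\frac\delta4\,\mathbf 1_{G_\gamma}(z)\Big]
\le\lambda(z)+R_n(z).
\end{equation}
The matrix $(Dg^n_\gamma)_z$ is a product of $n$ factors. By \eqref{e.converge}, its $j$-th factor
converges to that of $Dg^n_z$ whenever $x_j^\Psi(z)\notin S^*$. The remaining $\nu_n(z)$ factors have
norm at most $\exp C$, and they cut the product into at most $\nu_n(z)+1$ pieces. By the definition
of $\omega_n$,
$$
\limsup_{\gamma\to0}\log\|(Dg_\gamma^n)_z\|\le n\lambda(z)+(\nu_n(z)+1)\,n\,\omega_n(z)+C\nu_n(z).
$$
The left hand side is also at most $nC$. This proves \eqref{e.pointwise} along the values of $\gamma$
for which $z\notin G_\gamma$.

Next consider a subsequence along which $z\in G_\gamma$. We may assume that
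$y_\gamma=g_\gamma^l(z)\in B_\gamma$ for one fixed $l\in(n/4,n/2]$. Then $y_\gamma$ converges to
$y=g^l(z)$, and $y\in B$. By the definition of $B$, all factors of index outside $[l+1,l+L]$ converge
to those of $Dg^n_z$. For the remaining block we use \eqref{e.passage}. Near the clean point $y$, the
two maps $T_{k,i'}$ with $i'\ne i$ are the identity, and $T_{k,i}$ tends uniformly to the identity.
So part (iii) of proposition~\ref{p.shears} and the continuity of $t$ give
$$
(Dg_\gamma^L)_{y_\gamma}\longrightarrow Df^L_{z_k}\,N(y)=Dg^L_y\,N(y).
$$
Consequently
$$
(Dg_\gamma^n)_z\longrightarrow Dg_y^{n-l}\,N(y)\,(Dg_y^{-l})^{-1}.
$$
As $\lambda(y)=\lambda(z)$, inequality \eqref{e.cancel} completes the proof of \eqref{e.pointwise}.

The functions in \eqref{e.pointwise} are uniformly bounded. Integrating, and using Fatou's lemma,
\eqref{e.inf} and \eqref{e.G}, we obtain
$$
\limsup_{\gamma\to0}\LE(\Psi_\gamma)\le\LE(\Psi)+\int R_n\,d\mu-\frac{\delta\kappa}{2560}.
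$$
Finally, \eqref{e.sparse} gives $\int\nu_n\,d\mu=n|S^*|\le|r_a|+|r_b|$ for every $n$, while
$\omega_n\to0$ almost everywhere. So $R_n\to0$ in measure, and $\int R_n\,d\mu\to0$. Taking $n$ large
and then $\gamma$ small, we find an admissible map with
$\LE(\Psi_\gamma)<\LE(\Psi)-\delta\kappa/3000=\LE(\Psi)-2c$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of theorem~\ref{t.main}]
Suppose $f_{\Phi_0}$ is not Anosov. Let $C_0\ge1$ bound $\log\|Df_\Phi\|$ over all
$10\eps$-perturbations $\Phi$ of $\Phi_0$. Proposition~\ref{p.switch} gives a smooth such
perturbation with $\mu(\T^2\setminus\Sigma(\Phi,\eps))<\delta/C_0$. It satisfies the hypothesis of
proposition~\ref{p.lower}. We obtain a smooth $11\eps$-perturbation $\Psi$ of $\Phi_0$ with
$\LE(\Psi)\le4\delta$. Since $\eps$ and $\delta$ are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t.dichotomy}]
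For each $n\ge1$, consider the set of $\Phi$ such that $f_\Phi$ is Anosov or $\LE(\Phi)<1/n$. It is
open, and it is dense by theorem~\ref{t.main}. The intersection of these sets is the required
residual set.

Theorem~\ref{t.main} also shows that $\LE$ is discontinuous at $\Phi$ if $f_\Phi$ is not Anosov and
$\LE(\Phi)>0$. At a zero of $\LE$, continuity follows from upper semi-continuity. If $f_\Phi$ is
Anosov, then $\LE(\Phi)=\int\log\|Df_\Phi|_{E^u}\|\,d\mu$, and the unstable bundle depends
continuously on the map.
\end{proof}

\begin{proof}[Proof of theorem~\ref{t.potential}]
Let $\Phi_V(x)=2x+V'(x)$. By (F4), $f_{\Phi_V}$ is never Anosov. An $\eps$-perturbation of $\Phi_V$
differs from it by a function with zero mean, so it equals $\Phi_{\widetilde V}$ for a potential
$\widetilde V$ that is $\eps$-close to $V$ in the $C^2$ norm. By theorem~\ref{t.main}, the open sets
$\{V:\LE(\Phi_V)<1/n\}$ are dense. Their intersection $\mathcal R$ is residual.
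\end{proof}

\begin{proof}[Proof of corollary~\ref{c.family}]
The potentials $V$ such that $KV\in\mathcal R$ for every rational $K\ne0$ form a residual set. For
such $V$, the non-negative function $K\mapsto\LE(\Phi_{KV})$ is upper semi-continuous and vanishes on
a dense set. Its zero set is therefore a dense $G_\delta$.
\end{proof}

\end{document}
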